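\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\p}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vp}{\varphi}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\TT}{{\cal T}}
\newcommand{\MM}{{\cal M}}
\newcommand{\PP}{{\cal P}}
\newcommand{\DD}{{\cal D}}
\newcommand{\tw}{\widetilde w}
\newcommand{\tg}{\widetilde\gamma}
\newcommand{\tN}{\widetilde N}
\newcommand{\tp}{\widetilde p}
\newcommand{\bu}{{\sf u}}
\newcommand{\be}{{\sf e}}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\newcommand{\supp}{\mathop{\rm supp}\nolimits}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\begin{document}
\title{Whitham averaging for the damped and forced KdV equation}
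\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the KdV equation with a weak damping and a weak force,
$$
u_t+u_{xxx}-6uu_x=\nu\big(F(\nu x,\nu t)-\alpha(\nu x,\nu t)\,u\big),\qquad \alpha\ge0,
$$
we study solutions at distances and times of order $\nu^{-1}$, as $\nu\to0$. We prove that a slowly modulated $n$-gap wave, for any $n$ and any amplitude, remains such a wave and that its parameters obey the perturbed Whitham equations, as long as these have a classical solution. For general initial data, every limit of the local density of states solves a closed kinetic equation. For solutions of a fixed period, with $\alpha=1$ and $F=0$, the KdV actions satisfy $I(t)=e^{-2\nu t}I(0)+o(1)$. The results need no randomness and no non-resonance condition, and there is no exceptional set of initial data.
\end{abstract}

\tableofcontents

\section{Introduction}
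In this work we study the KdV equation, perturbed by a damping and a force which slowly depend on space and time:
\begin{equation}\label{kdv}
u_t+u_{xxx}-6uu_x=\nu\big(F(\nu x,\nu t)-\alpha(\nu x,\nu t)\,u\big),\qquad x\in\R/2\pi\nu^{-1}\Z .
\end{equation}
Here $0<\nu\le1$, and $\alpha\ge0$ and $F$ are smooth functions of the slow variables
$$
X=\nu x\in S^1=\R/2\pi\Z,\qquad T=\nu t\in[0,T_*].
$$
The initial data $u_0^\nu$ are real and smooth, and satisfy
\begin{equation}\label{data}
\sup|u_0^\nu|+\nu\int(\p_xu_0^\nu)^2\,dx\le C
\end{equation}
uniformly in $\nu$. We are interested in the limit $\nu\to0$.

An averaging principle for a perturbed KdV equation was established by Kuksin and Piatnitski \cite{KP08} and completed by Kuksin \cite{K10}. These works treat solutions of a fixed period, and use a random force to push the solutions out of resonances. The appendix to \cite{K10} places them inside a much larger problem, going back to Whitham \cite{Wh}: to describe solutions of a perturbed KdV equation whose parameters drift both in time and in space. The averaged equations for this problem have long been known, but they are used as a postulate. We prove that for \eqref{kdv} they are correct.

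Let us recall these equations. Take $n\ge0$ and $E=(E_0<E_1<\dots<E_{2n})$. The segments $[E_0,E_1],[E_2,E_3],\dots,[E_{2n},\infty)$ are called the {\it bands}, and the components of their complement in $\R$ are the {\it gaps}. Using principal branches, put
$$
\kappa=(-z)^{1/2},\qquad Y(z)=\prod_j(E_j-z)^{1/2}.
$$
There are unique real polynomials $P$ and $Q$ such that $P/Y$ and $Q/Y$ have zero integrals over each bounded gap, and
\begin{equation}\label{PQ}
P/Y=(2\kappa)^{-1}+O(\kappa^{-3}),\qquad Q/Y=-6\kappa+O(\kappa^{-3}),\qquad z\to\infty .
\end{equation}
The polynomial $P$ has degree $n$, with one zero $c_i$ in each bounded gap. The {\it perturbed Whitham equations} for \eqref{kdv} are
\begin{equation}\label{whit}
\p_TE_j=v_j\,\p_XE_j+F-\alpha\big(2E_j-\tfrac16v_j\big),\qquad v_j=\frac{Q(E_j)}{P(E_j)},\quad 0\le j\le2n .
\end{equation}
This is a diagonal quasilinear system, so it is locally well posed in $C^1$.

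Denote by $\TT_E$ the torus of $n$-gap potentials with the band edges $E$. A real function $q(x)$ belongs to $\TT_E$ if and only if
\begin{equation}\label{torus}
2\Pi\Pi_{xx}-\Pi_x^2-4(q-z)\Pi^2=-Y^2
\end{equation}
for some $\Pi(x,z)=\frac12\prod_{i=1}^n(\mu_i(x)-z)$ with $\mu_i(x)\in[E_{2i-1},E_{2i}]$. In this case $\Pi/Y$ is the diagonal of the Green function of $-\p_x^2+q$, and the means of $\Pi$ over long intervals converge to $P$, uniformly in $q\in\TT_E$; see \cite{FFM,GH}. For a function $u(x)$ and $\ell>0$ we set
$$
{\rm d}_\ell(u;X,E)=\inf_{q\in\TT_E}\ \max_{|x|\le\ell}\,|u(\nu^{-1}X+x)-q(x)| .
$$

\noindent{\bf Theorem A.} {\it Let $E(X,T)$ be a $C^1$-solution of \eqref{whit} on $S^1\times[0,T_*]$, with $E_0<\dots<E_{2n}$. Let $u^\nu$ solve \eqref{kdv}, \eqref{data}, and assume that for each $\ell$
\begin{equation}\label{prep}
{\rm d}_\ell\big(u_0^\nu;X,E(X,0)\big)\to0\quad\text{in measure on } S^1 .
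\end{equation}
Then for each $\ell$
\begin{equation}\label{concl}
{\rm d}_\ell\big(u^\nu(\cdot,T/\nu);X,E(X,T)\big)\to0\quad\text{in measure on } S^1\times[0,T_*].
\end{equation}
Moreover, for every $T$ the functions $u^\nu(X/\nu,T/\nu)$ converge weakly in $L^2(S^1)$ to $\sum E_j-2\sum c_i$.}
\smallskip

The proof is completed in Section~5. Assumption \eqref{prep} holds for the usual Whitham ansatz, that is, for the $n$-gap formula with slowly varying $E$ and with any phases $\nu^{-1}S(\nu x)$ such that $S'$ converges to the wave vector. No correction terms are needed.

For the unperturbed equation the system \eqref{whit} was derived in \cite{Wh} when $n=1$, and in \cite{FFM} for any $n$. Formal modulation equations for perturbations of KdV are obtained in \cite{FM,GP,AKN,DN,Kam}. The classical rigorous results \cite{LL,Ven,DVZ} concern the unperturbed equation with special initial data, and are based on inverse scattering. That method does not apply to \eqref{kdv}, since in time $\nu^{-1}$ the perturbation changes the spectral data by order one. Whitham's equations have also been justified at the linearised level \cite{JZ}, and for plane waves of nonlinear Schr\"odinger equations \cite{DS,BKS}. We know of no earlier justification of the multiphase equations for a perturbed KdV.

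Theorem A is deduced from a result on arbitrary initial data. Let $L=-\p_x^2+u$, regarded as an operator on the line. Its {\it local density of states} at $x$ is the measure $\chi\mapsto\chi(L)(x,x)$, where $\chi(L)(x,x')$ is the integral kernel of $\chi(L)$.
\smallskip

\noindent{\bf Theorem B.} {\it Let $u^\nu$ solve \eqref{kdv}, \eqref{data}. Any sequence $\nu\to0$ has a subsequence along which the local density of states weakly converges to a measure $N(X,T;d\lambda)$, and
\begin{equation}\label{kin}
\p_TN=\p_X(vN)+\p_\lambda\Big(\big(2\alpha\lambda-F-\tfrac16\alpha v\big)N\Big).
\end{equation}
The function $v(X,T;\cdot)$ is determined by the measure $N(X,T;\cdot)$ alone, through the linear problem of Lemma~\ref{l_state}.}
\smallskip

This is proved in Section~3. Equation \eqref{kin} is the kinetic equation of a soliton gas \cite{Zak,El}, with a force term of the kind predicted in generalized hydrodynamics \cite{DY,BAC}. For the unperturbed Toda lattice with random data of small density, such an equation was recently derived by Aggarwal and Nicoletti \cite{AN}; see also \cite{Agg}.

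Finally we return to the setting of \cite{K10}: solutions of period $2\pi$ and zero mean value, with the KdV actions $I=(I_1,I_2,\dots)$.
\smallskip

\noindent{\bf Theorem C.} {\it Let $u_t+u_{xxx}-6uu_x=-\nu u$. Then for every $M$
$$
\sup_{\|u(0)\|_{H^1}\le M}\ \sup_{t\ge0}\ \sum_{j\ge1}j\,\big|I_j(u(t))-e^{-2\nu t}I_j(u(0))\big|\to0\quad\text{as}\quad\nu\to0 .
$$}

The deterministic averaging theorems of Huang \cite{H1,H2} (see also \cite{HK}) apply to smoothing perturbations and hold for most initial data. Exceptional data are normally unavoidable even in finite dimension, because of capture into resonance. Theorem~C says that for the linear damping there are none.

Our proofs never show that a solution equidistributes on a torus. Instead, we average the local conservation laws, carried by the Weyl solutions of $L$. The averaged source turns out to be a combination of averaged densities and fluxes. The fluxes are then determined by a pointwise identity (Lemma~\ref{l_id}), which shows that the velocities of the conserved densities are ordered in the same way as their spectral parameters. This identity is the crucial point of the work. Near a finite-gap spectrum the ordering implies a Lipschitz estimate for the velocity, and a uniqueness theorem for \eqref{kin} follows (Section~4).

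Several ingredients are borrowed. The function $w$ below is that of Johnson and Moser \cite{JM}, and the density $\rho$ comes from Kotani \cite{Kot}. Conservation laws for the Green function are used systematically by Killip and Vi\c san \cite{KV}. Products of densities and fluxes are averaged by the div--curl lemma of Murat and Tartar \cite{Mur}; in physics this factorisation is associated with Zamolodchikov \cite{Zam}. The uniqueness proof is in the spirit of Yudovich's argument for the Euler equation.

Let us say what is not proved. Theorem~A does not describe the phases, and it stops when the solution of \eqref{whit} breaks or a gap or a band closes. In Theorem~B we do not prove that the limit is unique for general data. We do not treat the viscous damping $\nu u_{xx}$, used in \cite{KP08,K10}.

\medskip
\noindent{\it Agreements.} Functions of $(x,t)$ are also regarded as functions of $(X,T)$, and weak limits are taken in these variables. Constants do not depend on $\nu$. We write $z=\lambda+iy$, where $y>0$ unless stated otherwise. Harmonic functions of $z$ are extended to $y<0$ evenly, unless stated otherwise.

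\noindent{\it Notations.} $\MM$ is the Hardy--Littlewood maximal operator in $x\in\R$. We write $f\lesssim g$ if $|f|\le Cg$, where for $|z|\le R$ the constant is bounded by $C_R\,y^{-k}$ with some fixed $k$.

\section{Preliminaries}

\subsection{A priori estimates}
\begin{lemma}\label{l_apr}
For $0\le T\le T_*$ we have $L\ge-C$, $\ \int_{S^1}(u_x^2+|u|^3)\,dX\le C$ and $|u|\le C\nu^{-1/2}$.
\end{lemma}
\begin{proof}
Clearly $\int u^2dX\le C$. Let $\lambda_0$ be the bottom of the spectrum of $L$, and $\psi_0>0$ the periodic ground state, normalised in $L^2$ on the period. The KdV flow preserves $\lambda_0$, and $u\psi_0=\lambda_0\psi_0+\psi_{0xx}$. So
$$
\frac{d\lambda_0}{dT}=\int(F-\alpha u)\psi_0^2\,dx=\int\Big(\big(F-\alpha\lambda_0-\tfrac12\alpha_{xx}\big)\psi_0^2+\alpha\psi_{0x}^2\Big)dx .
$$
This is $\ge-C$ when $\lambda_0\le0$. Since also $\lambda_0$ is at most the mean of $u$, we get $|\lambda_0|\le C$.

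Put $r=\psi_{0x}/\psi_0$. Then $u-\lambda_0=r_x+r^2$, and
$$
\int\big(\tfrac12u_x^2+(u-\lambda_0)^3\big)dX=\int\big(\tfrac12r_{xx}^2+5r^2r_x^2+r^6\big)dX .
$$
As $\int|r_x|^3=-2\int r|r_x|r_{xx}$, the right-hand side controls $\int(u_x^2+|u-\lambda_0|^3)dX$. Hence the Hamiltonian $H=\int(\frac12u_x^2+u^3)dX$ satisfies $\int(u_x^2+|u|^3)dX\le C(C+H)$. Therefore $dH/dT\le C(C+H)$, which gives the second estimate. The third follows from the bound $u^2\le C+2\int|uu_x|\,dx$.
\end{proof}

The Galilean transformation $u\mapsto u(x+6ct,t)+c$ preserves the class of equations \eqref{kdv}. It shifts $\lambda$ by $c$ and $v$ by $6c$, and replaces $F$ by $F+c\alpha$. All our statements are covariant under it. So from now on we assume that $L\ge1$, and in Theorem~A also that $E_0\ge1$.

Set $U=1+(\MM u^2)^{1/2}$. Then
\begin{equation}\label{U}
|u|\le U\le C\nu^{-1/2},\qquad\int_{S^1}U^3\,dX\le C,\qquad \MM(U^{3/2})\le CU^{3/2}.
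\end{equation}
The last inequality is the Coifman--Rochberg theorem \cite{CR}, which says that $\MM((\MM f)^s)\le C_s(\MM f)^s$ for $0<s<1$.

\subsection{Weyl functions}
For a quantity $f$ which depends on the potential, we write
$$
\p_tf=\p_t^0f+\nu\,\delta f .
$$
Here $\p_t^0$ is the derivative along the KdV vector field, and $\delta$ is the derivative in the direction $h=F-\alpha u$. The KdV flow is the compatibility condition for the system
\begin{equation}\label{lax}
\psi_{xx}=(u-z)\psi,\qquad\p_t^0\psi=(2u+4z)\psi_x-u_x\psi .
\end{equation}
Let $\psi$ and $\psi_-$ be its solutions, decaying as $x\to+\infty$ and $x\to-\infty$ respectively. Put
$$
m=\frac{\psi_x}\psi=a+ib,\qquad m_-=-\frac{\p_x\psi_-}{\psi_-},\qquad G=-\frac1{m+m_-}.
$$
These functions are analytic in $z$ and have positive imaginary parts, and $G$ is the diagonal of the kernel of $(L-z)^{-1}$. Let $A(x)=\int_x^\infty|\psi|^2$. Then $yA=\Im(\overline\psi\psi_x)$, so
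$$
\rho:=|\psi|^2/A=y/b>0 .
$$
In particular, $|G|\le\rho/y$ and $|m|\le\rho|m|^2/y$.

\begin{lemma}\label{l_weyl}
With an absolute constant $C$,
\begin{equation}\label{loc}
\rho\le C(U+|z|)^{1/2},\qquad\rho|m|^2\le C(U+|z|)^{3/2}.
\end{equation}
Moreover, $\delta m\lesssim U^{3/2}b$. The same holds for $m_-$.
\end{lemma}
\begin{proof}
Take $l=c(U(x)+|z|)^{-1/2}$ with a small $c$. Then $l\int_x^{x+l}|u-z|\le2c^2$, so on $[x,x+l]$ the solution $\psi$ is close to its linear Taylor polynomial. Hence $|\psi(x)|^2+l^2|\psi_x(x)|^2\le Cl^{-1}A(x)$, which is \eqref{loc}.

Next, $L-\lambda_0=D^*D$ with $D=\p_x-r$. Multiplying the equation by $\overline\psi$ times a squared cut-off, we get $\int_{x+1}^{x+2}|D\psi|^2\le C(1+|z|)\int_x^{x+3}|\psi|^2$. Since $yA=\Im(\overline\psi D\psi)$, this gives
$$
yA(x+3)\le C(1+|z|)^{1/2}\big(A(x)-A(x+3)\big).
$$
So $A(x')\le Ce^{-c(x'-x)}A(x)$ for $x'\ge x$, where $c^{-1}\lesssim1$. Now $\delta m=-\psi(x)^{-2}\int_x^\infty h\psi^2$ and $|\psi|^2=\rho A$. Therefore
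$$
\delta m\lesssim\rho^{-1}\int_x^\infty e^{-c(x'-x)}U^{3/2}dx'\lesssim\rho^{-1}U^{3/2}
$$
by \eqref{U}.
\end{proof}

The entries of the Weyl matrix are
$$
M_0=G,\qquad M_1=\tfrac12G_x=Gm+\tfrac12,\qquad M_2=-Gmm_- .
$$
They satisfy
\begin{equation}\label{Mi}
M_i\lesssim U^{(1+i)/2},\qquad\delta M_i\lesssim U^{2+i/2},\qquad i=0,1,2 .
\end{equation}
Indeed, $|Gm|\le|m|/b$ and $|M_2|\le|m|^2/b$. Further,
$$
\delta M_0=G^2(\delta m+\delta m_-),\quad\delta M_1=G^2(m\,\delta m_--m_-\delta m),\quad\delta M_2=G^2(m^2\delta m_-+m_-^2\delta m).
$$
By Lemma~\ref{l_weyl} these are $\lesssim U^{3/2}$ times $\Im M_0$, $(\Im M_0\Im M_2)^{1/2}$ and $\Im M_2$ respectively.

The measures $S_i(d\mu)=\pi^{-1}\Im M_i(\mu+i0)\,d\mu$ form the spectral matrix of $L$ at $x$. This matrix is non-negative, and $S_0$ is the local density of states. Let $\vp$ stand for a real solution of \eqref{lax} with $z$ replaced by $\mu\in\R$. For $\chi\in C_0^\infty(\R)$ and a quadratic form in $(\vp,\vp_x)$, with coefficients depending on $(x,t,\mu)$, we define
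$$
\big[k_0\vp^2+k_1\vp\vp_x+k_2\vp_x^2\big]_\chi=\sum_i\int\chi\,k_i\,S_i(d\mu).
$$
The $M_i$ are symmetrised products of $\psi$, $\psi_-$ and their derivatives, divided by the Wronskian. So they, and hence the $S_i$, obey the same linear equations in $x$ and $t$ as $\vp^2,\vp\vp_x,\vp_x^2$. Consequently, any differential identity which is linear in these three quantities remains true after applying $[\,\cdot\,]_\chi$. By the Helffer--Sj\"ostrand formula, the bounds \eqref{Mi} hold for $\int\chi\,dS_i$ as well.

\subsection{Conservation laws}
Let us denote
\begin{align*}
j&=(2u+4z)m,&J&=(8z-2u)M_0+4M_2=(12z-6u)G+2G_{xx},\\
V&=4|m|^2+8\lambda-2u,&J_\vp&=(8\mu-2u)\vp^2+4\vp_x^2 .
\end{align*}
Differentiating $yA=\Im(\overline\psi\psi_x)$ with the help of \eqref{lax}, we find that $\p_t^0A=V\p_xA$. From this and \eqref{lax},
\begin{equation}\label{cons}
\p_t^0m=\p_x(j-u_x),\quad\p_t^0G=\p_xJ,\quad\p_t^0\rho=\p_x(V\rho),\quad\p_t^0\vp^2=\p_xJ_\vp .
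\end{equation}

We write $f\simeq g$ if $f-g$ is a finite sum of terms $\p_xf_1$, $\p_x^2f_1$ and $\p_t^0f_2$, where $f_1,f_2,\delta f_2\lesssim U^4$. We have $\p_x=\nu\p_X$ and $\p_t^0=\nu\p_T-\nu\delta$, while $\nu\int U^4dX\le C\nu^{1/2}$. So in this case $f-g\to0$ in the sense of distributions.

\begin{lemma}\label{l_eq}
We have
\begin{gather*}
\p_zm\simeq G,\qquad\p_zj\simeq J,\qquad\delta m\simeq-Gh,\qquad2m\simeq-1/G,\\
\rho\simeq-2\Re m,\qquad-2\Re j\simeq V\rho\simeq\rho\big(6\lambda+6b^2+2a^2+(2a+\rho)^2\big).
\end{gather*}
\end{lemma}
\begin{proof}
Write $m'=\p_zm$. The relations $m_x=u-z-m^2$ and $G_x=G(m-m_-)$ give
$$
m'=G+(Gm')_x,\qquad\delta m=-Gh+(G\,\delta m)_x,\qquad2m=-1/G+(\log G)_x .
$$
Since $\p_t^0G=(2u+4z)G_x-2u_xG$ and $\p^0_tm'=(2u+4z)m'_x+2u_xm'+4m_x$, we also have
$$
\p_t^0(Gm')=(2u+4z)(m'-G)+4Gm_x=\p_zj-J .
$$
As $\log A=2\Re\log\psi+\log(b/y)$,
$$
\rho=-2\Re m-\p_x\log b,\qquad V\rho=-2\Re(j-u_x)-\p_t^0\log b .
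$$
The last relation of the lemma is obtained by adding $\p_x(2\rho a+\frac12\rho^2)$ to $V\rho$, using that $\rho_x=(2a+\rho)\rho$ and $a_x=u-\lambda-a^2+b^2$.

All the terms under the derivatives satisfy the required bounds, by Lemma~\ref{l_weyl}. For $Gm'$ we use that $|G|\le1/b$, $|m'|\le b/y$ and $\delta m'\lesssim U^{3/2}b$; the last bound follows from the Cauchy and Harnack inequalities.
\end{proof}

\subsection{The ordering identity}
\begin{lemma}\label{l_id}
Let $\epsilon=\mu-\lambda\ne0$ and $\zeta=\rho(\vp_x-\overline m\vp)=\xi+iy\vp$. Then
\begin{equation}\label{ident}
\begin{split}
\rho J_\vp-V\rho\,\vp^2={}&\frac\rho\epsilon\Big((\xi-3\epsilon\vp)^2+(3\epsilon^2-y^2)\vp^2\Big)\\
&+\p_x\Big(4\xi\vp+\frac{V|\zeta|^2-4\Re\big((\mu-z)\zeta^2\big)}{8\epsilon^2}\Big)-\p_t^0\frac{|\zeta|^2}{8\epsilon^2}.
\end{split}
\end{equation}
\end{lemma}
The computation is given in the Appendix. If $\lambda\notin\supp\chi$, then after applying $[\,\cdot\,]_\chi$ the second line of \eqref{ident} is $\simeq0$. Indeed, \eqref{loc} and \eqref{Mi} show that $[\,|\zeta|^2/\rho\,]_\chi\lesssim U^2$ and $V\rho\lesssim U^{3/2}$. So all terms under the derivatives are $\lesssim U^{7/2}$. Since $\delta\rho\lesssim U^2$ and $\delta(\rho m)\lesssim U^{5/2}$, we also have $\delta[\,|\zeta|^2]_\chi\lesssim U^4$.

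\section{Averaged equations}
Take any sequence $\nu\to0$. The functions $m$, $j$, $G$, $J$ and $uG$ are analytic in $z$ and $\lesssim U^{5/2}$. So they are bounded in $L^{6/5}(S^1\times[0,T_*])$. Passing to a subsequence we achieve that they, as well as $u$ and the powers of $U$ used below, converge weakly. We denote weak limits by $\lan\cdot\ran$ and set
$$
w=\lan m\ran,\quad\tw=\lan j\ran,\quad\gamma=-\Re w,\quad\tg=-\Re\tw,\quad\bu=\lan u\ran,\quad\be=\lan U^2\ran .
$$
For a.e.\ $(X,T)$ the functions $w$ and $\tw$ are analytic in $z$. We have $\bu\in L^\infty_TL^3_X$ and $\be\in L_T^\infty L_X^{3/2}$. Also $\bu\ge1$, since $u=\lambda_0+r_x+r^2$. By Lemma~\ref{l_eq},
\begin{equation}\label{lims}
w'=\lan G\ran,\quad\tw'=\lan J\ran=12zw'-6\lan uG\ran,\quad2\gamma=\lan\rho\ran,\quad2\tg=\lan V\rho\ran,
\end{equation}
where $'=\p_z$. We define a measure $N\ge0$ and a signed measure $\tN$, both locally finite and supported in $[1,\infty)$, by the relations
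$$
\int\chi\,dN=\big\lan[\vp^2]_\chi\big\ran,\qquad\int\chi\,d\tN=\big\lan[J_\vp]_\chi\big\ran .
$$
Then $\pi N$ and $\pi\tN$ are the boundary values of $\Im w'=\p_y\gamma$ and $\Im\tw'=\p_y\tg$.

The equation $\p_Tm=\p_X(j-u_x)+\delta m$, together with Lemma~\ref{l_eq} and \eqref{lims}, gives the {\it averaged equation}
\begin{equation}\label{aver}
\p_Tw=\p_X\tw+(2\alpha z-F)\,w'-\tfrac16\alpha\,\tw' .
\end{equation}
The same equation shows that the curves $T\mapsto m$ are equicontinuous in the weak topology of $L^2(S^1)$. So $m$ converges weakly to $w$ for every $T$, and $w$ is weakly continuous in $T$.

It remains to find $\tw$ in terms of $w$. We will use the following form of the div--curl lemma \cite{Mur}. {\it Let $\p_T\rho_i=\p_Xj_i+s_i$, $i=1,2$, where $\rho_i,j_i$ converge weakly in $L^2$ and $s_i$ are bounded in $L^{3/2}$. Then $\rho_1j_2-\rho_2j_1$ converges to $\lan\rho_1\ran\lan j_2\ran-\lan\rho_2\ran\lan j_1\ran$ in the sense of distributions.} It applies to the pairs $(\rho,V\rho)$, $(G,J)$ and $([\vp^2]_\chi,[J_\vp]_\chi)$, since their fluxes are $\lesssim U^{3/2}$ and their sources are $\lesssim U^2$.

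\begin{proposition}\label{p_state}
For a.e.\ $(X,T)$ the following holds.

(i) In the sector $y\ge|z|/10$, $|z|\ge1$,
$$
\big|w+\kappa+\bu/2\kappa\big|+\big|\tw'+6\kappa\big|\le C\be\,|\kappa|^{-3}.
$$

(ii) $\gamma>0$, and the function $v(z):=\tg(z)/\gamma(z)$ satisfies $v\ge6\lambda$.

(iii) For every $z$,
\begin{equation}\label{order}
\tN\le v(z)N\ \text{ on }(-\infty,\lambda-y),\qquad\tN\ge v(z)N\ \text{ on }(\lambda+y,\infty).
\end{equation}
\end{proposition}
\begin{proof}
(i) Let $G_0=(2\kappa)^{-1}e^{-\kappa|x-x'|}$. In the sector, $\int u(x')^2|G_0|^2dx'\le CU^2|\kappa|^{-3}$ and $\|(L-z)^{-1}\|\le C|\kappa|^{-2}$. So the second resolvent identity gives
$$
\Big|G-\frac1{2\kappa}+\int G_0^2\,u(x')\,dx'\Big|\le CU^2|\kappa|^{-5}.
$$
Using this when $U\le c|z|$, and \eqref{loc} otherwise, we get
$$
|G-1/2\kappa|\le CU|\kappa|^{-3},\qquad|1/G-2\kappa|\le CU^{3/2}|\kappa|^{-1}.
$$
Hence $w+\kappa\to0$ at infinity, and
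$$
w'=\frac1{2\kappa}-\frac\bu{4\kappa^3}+O(\be|\kappa|^{-5}),\qquad\lan uG\ran=\frac\bu{2\kappa}+O(\be|\kappa|^{-3}).
$$
Now (i) follows from \eqref{lims}.

(ii) The harmonic function $\gamma=\frac12\lan\rho\ran$ is non-negative, and is non-zero by (i). The bound for $v$ follows from the last relation in Lemma~\ref{l_eq}.

(iii) Let $\chi\ge0$ be supported in $(\lambda+y,\infty)$. Then $[\,\cdot\,]_\chi$ of the first term on the right of \eqref{ident} is non-negative, and the remaining terms tend to zero. By the div--curl lemma the left-hand side tends to $2\gamma\int\chi\,d\tN-2\tg\int\chi\,dN$. This proves the second inequality. On $(-\infty,\lambda-y)$ the sign of $\epsilon$ is reversed, which gives the first. It suffices to argue with countably many $z$ and $\chi$.
\end{proof}

From now until Theorem~\ref{t_kin} we fix a point $(X,T)$ where the proposition holds. The map $k=\sqrt z$ sends $\C\setminus[0,\infty)$ to a half-plane. The corresponding Poisson integral is
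$$
\PP f(z)=\frac1\pi\Re\int_0^\infty\frac{\kappa\,f(\mu)}{\mu-z}\,\frac{d\mu}{\sqrt\mu}.
$$
The function $\gamma$ is positive and harmonic in $\C\setminus[0,\infty)$. It increases with $y$, so it is locally bounded. In particular, $N$ has no atoms. The Herglotz theorem and (i) give $\gamma=\Re\kappa+\PP\gamma$ and $\int\gamma\mu^{-1/2}d\mu<\infty$. Thus
$$
w=-\kappa-\frac\kappa\pi\int_0^\infty\frac{\gamma(\mu)\,d\mu}{\sqrt\mu\,(\mu-z)} .
$$
Comparing this with (i) on the imaginary axis, we obtain the trace relations
\begin{equation}\label{trace}
\int_0^\infty\gamma\,\mu^{-1/2}d\mu=\frac\pi2\,\bu,\qquad\int_0^\infty\gamma\,\mu^{1/2}d\mu\le C\be .
\end{equation}
If $R\ge\bu$, then $|w|\le C\sqrt R$ for $|z|\le3R$, $y\ge R/2$. So
\begin{equation}\label{size}
\gamma(z)\le C\sqrt R\ \text{ for }|z|\le R,\qquad N([0,R])\le C\sqrt R\qquad(R\ge\bu).
\end{equation}

\section{Effective velocity}

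\subsection{A bound for the velocity}
\begin{lemma}\label{l_growth}
With an absolute constant $C$, we have $|v(z)|\le C(|z|+\bu)$.
\end{lemma}
\begin{proof}
In view of (ii), only an upper bound is needed. Let $R\ge C_0\bu$, where $C_0$ is large.

The support of $N$ meets $[2R,3R]$. Otherwise $\gamma$ is harmonic in the disc with this diameter. Since $\gamma\ge\Re\kappa$, the Harnack inequality then gives $\gamma\ge c\sqrt R$ on the middle half of the segment. So $\bu\ge cR$ by \eqref{trace}, which is impossible for large $C_0$.

Put $z_R=5R+iR$. For $|z|\le R$ the inequalities \eqref{order} give $v(z)N\le\tN\le v(z_R)N$ on $[2R,3R]$. Hence $v(z)\le v(z_R)$. By (i) the number
$$
K=1+\sup_{R\ge C_0\bu}|v(z_R)|/R
$$
is finite, and we have shown that $|\tg|\le CK(|z|+C_0\bu)\gamma$.

By this bound and \eqref{trace}, the integral $\PP\tg$ converges. The function $\tg+4\Re\kappa^3-\PP\tg$ is harmonic in the upper $k$-half-plane, has polynomial growth, and vanishes on the boundary. So it is a polynomial. By (i) it is $o(|k|)$ in a sector, and hence vanishes:
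\begin{equation}\label{poisson}
\tg=-4\Re\kappa^3+\PP\tg .
\end{equation}
From here and \eqref{trace}, $|\tg(z_R)|\le CR^{3/2}+CK\sqrt R\,\bu$. As $\gamma(z_R)\ge c\sqrt R$, we get $K\le C+CK/C_0$. For large $C_0$ this bounds $K$.
\end{proof}

\subsection{The equation of state}
\begin{lemma}\label{l_state}
The harmonic function $\tg$ has the following properties.

(a) $|\tg|\le\,${\rm const}$\,(1+|z|)\gamma$, and $\tg+4\Re\kappa^3$ is bounded in the sector $y\ge|z|/10$.

(b) The ratio $v=\tg/\gamma$ extends continuously to all real points outside a countable set, and the boundary value of $\p_y\tg$ is $\pi vN$.

\noindent It is the only harmonic function with these properties.
\end{lemma}
Since $N$ determines $\gamma$, it also determines $v$. The problem (a), (b) is a potential-theoretic form of El's equation of state \cite{El}.

\begin{proof}
Property (a) is already proved. By \eqref{order}, $\tN$ has a locally bounded density with respect to $N$. Between any two real points we can insert a segment $[\lambda-y,\lambda+y]$, so this density may be chosen non-decreasing. Let $\mu$ be a continuity point of the density, which is a limit of $\supp N$ from both sides. Then by \eqref{order}, $v(z)$ tends to the value of the density as $z\to\mu$. Outside $\supp N$ both $\gamma>0$ and $\tg$ are harmonic, so $v$ is continuous there. Only countably many real points remain, and they have zero $N$-measure. This proves (b).

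Let $\Gamma=(v^1-v^2)\gamma$ be the difference of two solutions, and $\Phi(s)=\sqrt{1+s^2}-1$. Locally, $\p_y\Gamma$ is the Poisson integral of $\pi(v^1-v^2)N$ plus $O(y)$. Near $N$-a.e.\ point $\mu$ with $v^1(\mu)\ne v^2(\mu)$, the function $\Gamma$ has the sign of $v^1(\mu)-v^2(\mu)$. Therefore
$$
\liminf_{y\to0}\int\chi(\lambda)\,\Phi'(\Gamma)\,\p_y\Gamma\,d\lambda\ge0\qquad\text{for all }\chi\ge0 .
$$
By Green's formula, $\Phi(\Gamma)$ is subharmonic in $\C$.

Formula \eqref{poisson} holds for both solutions, so $\Gamma=\PP\Gamma$. By (a) and \eqref{trace}, the boundary values of $\Gamma$ are integrable with respect to $dk$. So the mean of $|\Gamma|$ over the disc $|z|\le R$ is $O(R^{-1/2})$. Since $0\le\Phi(\Gamma)\le|\Gamma|$, we conclude that $\Gamma=0$.
\end{proof}

The next result implies Theorem~B.

\begin{theorem}\label{t_kin}
Let $\beta=2\alpha\lambda-F-\frac16\alpha v$. Then, in the sense of distributions of $(X,T,\lambda)$,
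\begin{equation}\label{kin2}
\p_TN=\p_X(vN)+\p_\lambda(\beta N),\qquad\p_T\gamma=\p_X(v\gamma)+\p_\lambda(\beta\gamma)-2\alpha\gamma .
\end{equation}
The measure $N$ and the function $\gamma$ are weakly continuous in $T$.
\end{theorem}
\begin{proof}
Write \eqref{aver} as
$$
\p_Tw=\p_X\tw+\p_z\big((2\alpha z-F)w-\tfrac16\alpha\tw\big)-2\alpha w .
$$
Its derivative in $z$ is
$$
\p_Tw'=\p_X\tw'+\p_z\big((2\alpha z-F)w'-\tfrac16\alpha\tw'\big).
$$
Take the real part of the first equation and the imaginary part of the second, and let $y\to0$. The passage to the limit is justified since $w',\tw'\lesssim\lan U^{3/2}\ran$, while $\gamma$ and $\tg$ are bounded by $C\bu^{3/2}$ on bounded sets of $z$. Lemma~\ref{l_state} then gives \eqref{kin2}. The integrals of $N$ and $\gamma$ against a test function of $\lambda$ can be written as area integrals of $w$, so they are weakly continuous in $T$.
\end{proof}

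\subsection{The velocity near a finite-gap spectrum}
We again fix $(X,T)$, and start with a maximum principle.

\begin{lemma}\label{l_max}
Let $e,c\in\R$. If $|v-c|\le\omega$ for $R\le|z-e|\le2R$, then the same holds for $|z-e|\le R$.
\end{lemma}
\begin{proof}
Let $B$ be the disc $|z-e|<\frac54R$. Applying \eqref{order} at the points $e\pm\frac32R+\frac i4R$, we get $|\tN-cN|\le\omega N$ on $B\cap\R$. We prove that $\Gamma=\tg-(c+\omega)\gamma\le0$ in $B$; the lower bound is symmetric.

If $N(B\cap\R)=0$, then $\Gamma$ is harmonic and bounded in $B$, and we are done. Otherwise let $\mu_*=\sup(B\cap\supp N)$. If $z\in B$ and $\lambda+|y|<\mu_*$, then $N$ charges $B\cap(\lambda+|y|,\infty)$. So $v(z)\le c+\omega$ by \eqref{order}. In the domain $B\cap\{\lambda+|y|>\mu_*\}$ the function $\Gamma$ is harmonic and bounded, and it is $\le0$ at all non-real boundary points. So $\Gamma\le0$ there as well.
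\end{proof}

Let $s(\lambda)=\min_j|\lambda-E_j|$. We say that $w$ is {\it $d$-close to $E$} if $\gamma=0$ a.e.\ on the part of the bands where $s>d$, and $N=0$ on the part of the gaps where $s>d$.

\begin{lemma}\label{l_close}
There are $d_0,C>0$, locally uniform in $E$, with the following property. If $w$ is $d$-close to $E$ and $0<d\le d_0$, then
$$
|v(z)-v_j|\le Cd\qquad\text{for}\quad|z-E_j|\le3d,\quad 0\le j\le 2n .
$$
If $w$ is $d$-close to $E$ for all $d>0$, then $w'=P/Y$ and $\tw'=Q/Y$.
\end{lemma}
\begin{proof}
{\bf Step 1.} {\it Analytic continuation.} On the part of the real axis where $s>d$, both $w'$ and $\tw'$ are analytic. They are imaginary in the bands and real in the gaps. So $p=Yw'$ and $\tp=Y\tw'$ extend analytically to the complement of the segments $[E_j-d,E_j+d]$. They have polynomial growth, so
$$
p=P^*+\sum p_j,\qquad\tp=Q^*+\sum\tp_j .
$$
Here $P^*,Q^*$ are real polynomials, while $p_j,\tp_j$ are analytic outside the $j$-th segment and vanish at infinity. By \eqref{PQ} and (i), the differences $P^*-P$ and $Q^*-Q$ have degree less than $n$.

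Join fixed points of consecutive bands by $n$ fixed arcs in the upper half-plane. Since $\gamma$ and $\tg$ vanish at the ends, the integrals of $p/Y$ and $\tp/Y$ along these arcs have zero real parts. The same is true for $P/Y$ and $Q/Y$. These $n$ real parts determine a real polynomial of degree less than $n$: if they all vanish, then the polynomial has a zero in each bounded gap. Hence the coefficients of $P^*-P$ are bounded by $C$ times the maximum of the $|p_j|$ on the arcs. The same holds for $Q^*-Q$ and the $\tp_j$.

{\bf Step 2.} {\it Estimate of $p$.} As $\Im w'>0$, the function $\log w'$ is the Cauchy integral of $\pi^{-1}\arg w'(\mu+i0)\in[0,1]$, up to normalisation. Where $s>d$, this argument equals $\pi/2$ in the bands and $0$ in the unbounded gap. In the $i$-th bounded gap $w'$ increases, so its argument is $\pi$ to the left of some point $c_i^*$ of the closed gap, and $0$ to the right of it. The function $\frac12\prod(c_i^*-z)/Y$ has the same argument, and the same behaviour at infinity. Therefore
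$$
p(z)=\frac12\prod_i(c_i^*-z)\ \exp\int_{s(\mu)\le d}\frac{\vartheta(\mu)\,d\mu}{\mu-z},\qquad|\vartheta|\le1 .
$$
So $|p|\le C$ on the circles $|z-E_j|=2d$. By Cauchy's formula,
\begin{equation}\label{pj}
|p_j(z)|\le Cd/|z-E_j|\qquad\text{for}\quad|z-E_j|\ge3d ,
\end{equation}
and by Step~1, $P^*-P=O(d)$. We integrate $w'$ along the circle $|z-E_j|=3d$, starting from the band, and use that $\gamma$ increases with $y$. This gives $\gamma\le C\sqrt d$ for $|z-E_j|\le3d$.

{\bf Step 3.} {\it Estimate of $\tp$.} Put
$$
\omega=\max_j\sup_{|z-E_j|\le3d}|v-v_j| ,\qquad\Gamma_j=\tg-v_j\gamma .
$$
By Lemma~\ref{l_growth}, $\omega<\infty$. We have $|\Gamma_j|\le C\omega\sqrt d$ for $|z-E_j|\le3d$. Where $s>d$, the function $\Gamma_j$ continues harmonically across the real axis, oddly in the band and evenly in the gap. The interior gradient estimate gives $|\tp-v_jp|\le C\omega$ for $|z-E_j|=2d$. Hence
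\begin{equation}\label{tpj}
|\tp_j-v_jp_j|\le C\omega d/|z-E_j|\qquad\text{for}\quad|z-E_j|\ge3d ,
\end{equation}
and $Q^*-Q=O((1+\omega)d)$.

{\bf Step 4.} {\it Absorbing $\omega$.} Let $K\ge3$ and let $Kd$ be small. The polynomial $Q-v_jP$ vanishes at $E_j$. So for $Kd\le|z-E_j|\le2Kd$ the estimates above give
$$
p=P(E_j)+O(Kd+1/K),\qquad\tp-v_jp=O(Kd+\omega/K),
$$
with constants independent of $K$. Write $|z-E_j|=R$, and let $\theta\in[0,\pi]$ be the angle, measured from the band. We integrate along the circle from $\theta=0$, where $\gamma=\Gamma_j=0$. Since $P(E_j)\ne0$, for large $K$ and small $Kd$ we get
$$
\gamma\ge c\sqrt R\,\theta,\qquad|\Gamma_j|\le C(Kd+\omega/K)\sqrt R\,\theta .
$$
So $|v-v_j|\le C(Kd+\omega/K)$ in this annulus. By Lemma~\ref{l_max}, $\omega\le C(Kd+\omega/K)$. We fix $K$ large and then choose $d_0$. This gives $\omega\le Cd$.

The last assertion follows by letting $d\to0$ in \eqref{pj} and \eqref{tpj}.
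\end{proof}

\section{Uniqueness of solution}
In this section we show that a classical solution of the Whitham equations is the only limit with its initial value.

\begin{theorem}\label{t_uniq}
Let $E(X,T)$ be as in Theorem~A, and let $w'=P/Y$ at $T=0$. Then $w'=P/Y$ for all $T\le T_*$, and $\tw'=Q/Y$ for a.e.\ $(X,T)$.
\end{theorem}
\begin{proof}
We choose $d_0$ as in Lemma~\ref{l_close}, uniformly in $(X,T)$, and so small that the distances between the $E_j$'s exceed $10d_0$.

{\bf Step 1.} {\it A functional.} Let $0<D\le d_0$. Take a smooth non-decreasing function $\phi$ which vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and equals $1$ on $[D,\infty)$. Let $K>0$, and consider the times $T\le D/K$. We set
$$
\eta(X,T)=\int_{\rm bands}\phi(s-KT)\,\sqrt\lambda\,\gamma\,d\lambda+\int_{\rm gaps}\phi(s-KT)\,dN\ \ge0 .
$$
Then $\eta=0$ if and only if $w$ is $KT$-close to $E$. By \eqref{trace} and \eqref{size}, $\eta\in L^\infty_TL^1_X$. At $T=0$ we have $w'=P/Y$ and $w+\kappa\to0$, so $w=\int_{E_0}^zP/Y$. Therefore $\eta(\cdot,0)=0$.

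The transport operator, dual to \eqref{kin2}, is $\DD=\p_T-v\p_X-\beta\p_\lambda$. Due to the Whitham equations \eqref{whit},
\begin{equation}\label{edge}
\DD(\lambda-E_j)=(v-v_j)\big(\p_XE_j+\tfrac16\alpha\big)-2\alpha(\lambda-E_j).
\end{equation}
By Lemma~\ref{l_growth}, $|\DD\sqrt\lambda|\le C(1+\bu/\lambda)\sqrt\lambda$ in the bands. We test \eqref{kin2} with the weights from the definition of $\eta$, and get
\begin{equation}\label{eta}
\int_{S^1}\eta(X,T)\,dX\le\int_0^T\!\!\int_{S^1}(\Xi_1+\Xi_2)\,dX\,dT',
\end{equation}
where
\begin{align*}
\Xi_1&=\int_{\rm bands}\phi'\cdot(\DD s-K)\sqrt\lambda\,\gamma\,d\lambda+\int_{\rm gaps}\phi'\cdot(\DD s-K)\,dN,\\
\Xi_2&=C\int_{\rm bands}\phi\cdot(1+\bu/\lambda)\sqrt\lambda\,\gamma\,d\lambda .
\end{align*}
To justify this, we first cut off the weight at $\lambda\sim R$. For large $\lambda$ the weight does not depend on $X$. So the error at a point $(X,T)$ is at most $C\int_R^\infty(\sqrt\lambda+\bu\lambda^{-1/2})\gamma\,d\lambda$. It tends to zero as $R\to\infty$, and is dominated by $C(\be+\bu^2)\in L^1$.

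{\bf Step 2.} {\it Finite speed of propagation.} Take $D=d_0$. By \eqref{trace} and \eqref{size}, for $E_{2n}+2d_0\le R\le\bu$ we have
$$
\tfrac\pi2\bu\le C\sqrt{\bu R}+\eta/R .
$$
Choosing $R=c\,\bu$ with a small $c$, we find a constant $\Lambda$, independent of $K$, such that
\begin{equation}\label{coer}
\bu^2\le C\eta\qquad\text{whenever}\quad\bu>\Lambda .
\end{equation}
On the support of $\phi'$ we have $s\le2d_0$. So there $|\DD s|\le C_1\bu$, by \eqref{edge} and Lemma~\ref{l_growth}. We choose $K=C_1\Lambda$.

At the points where $\bu\le\Lambda$ we have $\Xi_1\le0$ and $\Xi_2\le C\Lambda\eta$. At the points where $\bu>\Lambda$, the bounds \eqref{size} and \eqref{trace} give $\Xi_1\le C\bu^{3/2}$ and $\Xi_2\le C\eta+C\bu^2$. By \eqref{coer}, in both cases $\Xi_1+\Xi_2\le C\eta$. Now \eqref{eta} and the Gronwall lemma show that $\eta=0$ for $T\le T_1:=\min(T_*,d_0/K)$. So for a.e.\ $(X,T)$ with $T\le T_1$, the function $w$ is $d_0$-close to $E$ and $\bu\le\Lambda$.

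{\bf Step 3.} {\it Improvement.} Let $T_2\le T_1$. Assume that for a.e.\ $(X,T)$ with $T\le T_2$ the function $w$ is $D$-close to $E$, where $D\le d_0$. By \eqref{edge} and Lemma~\ref{l_close}, $|\DD s|\le C_2D$ for $s\le2D$. The constant $C_2$ does not depend on $D$.

Let us fix $T_2=\min(T_1,1/2C_2)$, and use Step~1 with this $D$ and with $K=C_2D$. Then $\Xi_1\le0$ and $\Xi_2\le C\Lambda\eta$. So again $\eta=0$. Since $KT\le D/2$, we see that $w$ is $D/2$-close to $E$ for $T\le T_2$.

Starting from $D=d_0$ and iterating, we find that $w$ is $d$-close to $E$ for every $d>0$. By Lemma~\ref{l_close}, $w'=P/Y$ and $\tw'=Q/Y$ for a.e.\ $(X,T)$ with $T\le T_2$. By weak continuity, the first equality holds for every $T\le T_2$. The constants are uniform on $[0,T_*]$, so finitely many repetitions of the argument complete the proof.
\end{proof}

\section{Limiting shape of solutions}

\subsection{Proof of Theorem A}
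It suffices to prove the assertions along a subsequence of any sequence $\nu\to0$. We take the subsequence from Section~2.

On a set of uniformly bounded potentials, $G(x;z)$ depends continuously on the potential in the topology of locally uniform convergence. This follows from the resolvent identity and the exponential decay of the Green function. So by \eqref{prep}, at $T=0$ the mean of $G$ over $[X/\nu-\ell,X/\nu+\ell]$ is close, in measure, to the mean of $\Pi/Y$ for some $q\in\TT_{E(X,0)}$. Letting $\nu\to0$ and then $\ell\to\infty$, we get $w'=P/Y$ at $T=0$. Thus Theorem~\ref{t_uniq} applies.

Comparing $P/Y$ with the expansion of $w'$ at infinity, we find that $\bu=\sum E_j-2\sum c_i$. By \eqref{kdv} and Lemma~\ref{l_apr}, the curves $T\mapsto u^\nu$ are weakly equicontinuous in $L^2(S^1)$. So they converge weakly to $\bu$ for every $T$.

To prove \eqref{concl}, we extend $G$ and $J$ to the lower half-plane by complex conjugation. From the formula for $J$,
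$$
G(z)J(z_1)-G(z_1)J(z)\simeq12(z_1-z)\,G(z)G(z_1).
$$
The div--curl lemma and Theorem~\ref{t_uniq} give
$$
Y(z)Y(z_1)\,\big\lan G(z)G(z_1)\big\ran=\frac{P(z)Q(z_1)-P(z_1)Q(z)}{12(z_1-z)} .
$$
The right-hand side is a polynomial of degree at most $n$ in each variable. Let $\Delta$ be the divided difference of $YG$ at any $n+2$ distinct points of the upper half-plane. We apply this divided difference in $z$, and its complex conjugate in $z_1$. The result is $\lan|\Delta|^2\ran=0$. So $\Delta\to0$ {\it strongly} in $L^2(S^1\times[0,T_*])$.

Enumerate all such differences with rational nodes as $\Delta_1,\Delta_2,\dots$, and put $\Sigma=\sum2^{-l}\min(1,|\Delta_l|)$. Suppose that for some $\ell$ and $\varepsilon>0$, along a subsequence, the distance in \eqref{concl} exceeds $\varepsilon$ on a set of measure at least $\varepsilon$. By the maximal inequality, this set contains a point $(\nu x_\nu,\nu t_\nu)$ at which
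$$
\MM(U^3+u_x^2)\le C/\varepsilon,\qquad\MM\Sigma\to0 .
$$
We may assume that these points converge, and we denote by $E$ the limiting band edges.

On any bounded interval around $x_\nu$, the function $u$ is bounded in $H^1$ and $U$ is bounded. By Lemma~\ref{l_weyl}, $G$ is bounded there in $C^2$. So along a subsequence $u(x_\nu+\cdot,t_\nu)\to q$ and $G(x_\nu+\cdot,t_\nu;z)\to G_*$, locally uniformly. The limit $G_*$ is analytic in $z$ outside $[1,\infty)$, is real on $(-\infty,1)$, has non-negative imaginary part for $y>0$, and behaves as $1/2\kappa$ at infinity. Since $\MM\Sigma\to0$, the function $\Pi=YG_*$ is a polynomial in $z$ of degree $n$.

The listed properties imply that $\Pi=\frac12\prod(\mu_i-z)$, with one zero in the closure of each bounded gap. Passing to the limit in the identity
$$
2GG_{xx}-G_x^2-4(u-z)G^2=-1,
$$
we get \eqref{torus}. So $q\in\TT_E$. As $\TT_E$ depends continuously on $E$, this contradicts the choice of the points. \qed

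\subsection{Proof of Theorem C}
The arguments of Sections~1--3 remain valid if $\alpha$ is a constant which depends on $\nu$ and converges. So we may replace $\nu$ by $\nu'=1/\lceil1/\nu\rceil$ and take $\alpha=\nu/\nu'\to1$. Then a $2\pi$-periodic solution is a solution of \eqref{kdv}. By approximation we may assume that the initial data are smooth.

Take any sequence $\nu\to0$ and any data with $\|u^\nu(0)\|_{H^1}\le M$. Fix $T_*$, and pass to the subsequence from Section~2. By Lemma~\ref{l_apr}, for $T\le T_*$ the solutions stay in a ball of $H^1$, which is compact in $L^2$. The mean of $m$ over the period is the Floquet exponent of $L$. These means converge, uniformly in $T$, to the function $w(T;z)$, which now does not depend on $X$. Hence $w(T;\cdot)$ is the Floquet exponent of a periodic potential from this ball, and the edges of its gaps are continuous in $T$.

The function $\gamma$ vanishes on the bands of this potential. By the Flaschka--McLaughlin formula (see \cite{KaP}), the action $I_j$ is a constant multiple of the integral of $\gamma$ over the $j$-th gap. Fix $T_0$. The bands have positive length. So there is $\chi\in C_0^\infty(\R)$ such that, for all $T$ near $T_0$, $\chi=1$ on the $j$-th gap, $\chi=0$ on the other gaps, and $\chi'$ is supported in the bands. There $\gamma=0$, and hence $\beta\gamma=0$. The second equation in \eqref{kin2} gives
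$$
\frac d{dT}\int\chi\gamma\,d\lambda=-2\int\chi\gamma\,d\lambda .
$$
So the limiting actions satisfy $I_j(T)=e^{-2T}I_j(0)$.

The action map is continuous from $L^2$ to the space with the norm $\sum j|I_j|$. By compactness, the convergence holds in this norm, uniformly in $T\le T_*$. Finally, $\sum jI_j$ is a constant multiple of $\|u\|_{L^2}^2=e^{-2\nu t}\|u(0)\|_{L^2}^2$. So for $\nu t\ge T_*$ the sum in the theorem is at most $CM^2e^{-2T_*}$. Since $T_*$ is arbitrary, the theorem follows. \qed

\section{Appendix: proof of Lemma \ref{l_id}}
Put $\sigma=\mu-z=\epsilon-iy$. From the Riccati equation and the relation $\rho_x=(2a+\rho)\rho$,
\begin{equation}\label{a0}
\zeta_x=(m+\rho)\zeta-\overline\sigma\rho\vp .
\end{equation}
In particular, $\xi_x=(a+\rho)\xi-\rho(\epsilon+b^2)\vp$, while $\vp_x=a\vp+\xi/\rho$. Therefore
\begin{align*}
(\xi\vp)_x&=(2a+\rho)\xi\vp+\xi^2/\rho-\rho(\epsilon+b^2)\vp^2,\\
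\rho J_\vp-V\rho\vp^2&=8a\xi\vp+4\xi^2/\rho+\rho(8\epsilon-4b^2)\vp^2 .
\end{align*}
Hence
\begin{equation}\label{a1}
\rho J_\vp-V\rho\vp^2-4(\xi\vp)_x=12\epsilon\rho\vp^2-4\rho\xi\vp .
\end{equation}

Next consider the Wronskian $W=\psi\vp_x-\psi_x\vp=\psi\overline\zeta/\rho$. By \eqref{lax},
$$
W_x=-\sigma\psi\vp,\qquad\p_t^0W=-\sigma\big(4\psi_x\vp_x+(4\mu+4z-2u)\psi\vp\big).
$$
So
$$
(\p_t^0-V\p_x)W=-4\sigma\psi\,\big(m\zeta/\rho+\overline\sigma\vp\big).
$$
We have $|\zeta|^2=\rho|W|^2/A$, where $(\p_t^0-V\p_x)A=0$ and $\p_t^0\rho=\p_x(V\rho)$. It follows that
$$
\p_t^0|\zeta|^2-\p_x(V|\zeta|^2)=-8\Re(\sigma m\zeta^2)-8|\sigma|^2\rho\xi\vp .
$$
On the other hand, by \eqref{a0},
$$
4\p_x\Re(\sigma\zeta^2)=8\Re\big(\sigma(m+\rho)\zeta^2\big)-8|\sigma|^2\rho\xi\vp .
$$
We add these two equalities and use that $\Re(\sigma\zeta^2)=\epsilon(\xi^2-y^2\vp^2)+2y^2\xi\vp$:
\begin{equation}\label{a2}
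\p_t^0|\zeta|^2-\p_x\big(V|\zeta|^2-4\Re(\sigma\zeta^2)\big)=8\epsilon\rho\big(\xi^2-y^2\vp^2-2\epsilon\xi\vp\big).
\end{equation}
Dividing \eqref{a2} by $8\epsilon^2$ and adding the result to \eqref{a1}, we get on the right
$$
\frac\rho\epsilon\big(\xi^2-6\epsilon\xi\vp+(12\epsilon^2-y^2)\vp^2\big)=\frac\rho\epsilon\Big((\xi-3\epsilon\vp)^2+(3\epsilon^2-y^2)\vp^2\Big).
$$
This is \eqref{ident}. \qed

\end{document}
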